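\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rev}{\mathrm{Rev}}
\newcommand{\drev}{\mathrm{DRev}}
\newcommand{\srev}{\mathrm{SRev}}
\newcommand{\brev}{\mathrm{BRev}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\eps}{\varepsilon}

\title{On the Exact and Approximate Complexity of\\ Optimal Deterministic Mechanisms for an Additive Buyer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

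\begin{abstract}
We prove that revenue maximization by a deterministic mechanism, for one additive buyer with independent item values, is NEXP-complete. Two possible values per item suffice. The previous lower bound, due to Chen, Matikas, Paparas and Yannakakis, was \#P-hardness. The same construction shows that
\begin{enumerate}
\item no polynomial-time algorithm implements an optimal deterministic mechanism, unconditionally;
\item it is coNEXP-complete to recognize when item pricing, or grand bundling, is optimal; and
\item there is no fully polynomial-time approximation scheme unless P${}={}$NP.
\end{enumerate}
We complement this with an efficient polynomial-time approximation scheme for arbitrary discrete product distributions, for both deterministic and randomized mechanisms. It answers a question of Kothari, Mohan, Schvartzman, Singla and Weinberg. It also implies that menus of polynomial size earn any fixed fraction less than $1$ of the optimal revenue, which answers a question of Babaioff, Gonczarowski and Nisan.
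\end{abstract}

\section{Introduction}

A shop carries $n$ products, and its sales records show how a customer's willingness to pay for each of them is distributed. The shop is free to put any price on any combination of products. How difficult is it to find the prices that bring in the most money, or prices that are almost as good?

This is the \emph{optimal bundle-pricing} problem. The input is a product distribution $\calF=\calF_1\times\cdots\times\calF_n$, where each $\calF_i$ is an explicit list of nonnegative rational values and their probabilities. We write $|\calF|$ for its bit length. The seller posts a menu of bundles with prices. The buyer draws $v\sim\calF$, values a bundle $T$ at $\sum_{i\in T}v_i$, and takes the entry that maximizes value minus price, or nothing. The seller wants to maximize the expected payment. Menus of bundles are the same thing as deterministic truthful mechanisms. If entries may be lotteries over items, we get the \emph{optimal lottery-pricing} problem, which corresponds to randomized mechanisms.

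Chen, Matikas, Paparas and Yannakakis \cite{CMPY} proved that optimal bundle-pricing is \#P-hard when each $\calF_i$ has support size $2$. Their instances have two candidate solutions, and the difficulty is to count the valuations on which one does better than the other. The obvious upper bound is far higher. The problem is an integer program of exponential size, so its decision version is in NEXP. There is a similar gap for approximation: for general product distributions only constant factors were known to be achievable in polynomial time, while nothing ruled out a fully polynomial-time approximation scheme (FPTAS). This leaves two questions.
\begin{enumerate}
\item What is the exact complexity of optimal bundle-pricing?
\item How close to the optimum can one get in polynomial time?
\end{enumerate}
We answer both. Although an instance with support size $2$ consists of only $3n$ numbers, the problem is NEXP-complete. On the other hand, any fixed accuracy can be reached in polynomial time, though the running time cannot also be polynomial in the accuracy unless P${}={}$NP.

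\subsection{Our Results}

Let $\drev(\calF)$ and $\rev(\calF)$ be the optimal revenues of bundle-pricings and lottery-pricings. Let $\srev(\calF)$ and $\brev(\calF)$ be the optimal revenues from pricing the items separately and from pricing only the grand bundle. We begin with the algorithm.

\begin{theorem}\label{thm:ptas}
There are a computable function $f$ and a deterministic algorithm that, given $\calF$ and $\eps>0$, runs in time $f(\eps)\cdot|\calF|^{O(1)}$ and outputs:
\begin{enumerate}
\item a bundle-pricing with revenue at least $(1-\eps)\drev(\calF)$, which sells some items separately and offers at most $f(\eps)$ bundles of the other items;
\item a lottery-pricing with revenue at least $(1-\eps)\rev(\calF)$, which offers at most $f(\eps)$ lotteries and, for each item, one option to add a fixed probability of that item at a fixed price.
\end{enumerate}
It also estimates $\drev(\calF)$ and $\rev(\calF)$ within a factor $1\pm\eps$.
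\end{theorem}

The second part answers the additive case of Open Question~1 of \cite{KMSSW}, which asks for a scheme running in subexponential time. Its proof also settles Open Problem~1.6 of \cite{BGN}.

\begin{corollary}\label{cor:menu}
For each $\eps>0$ there is a constant $c$ such that every product distribution $\calF$ on $n$ items with $\rev(\calF)<\infty$, discrete or not, has a menu of at most $cn^{c}$ lotteries with revenue at least $(1-\eps)\rev(\calF)$.
\end{corollary}

Our main theorem determines the complexity of the exact problem. All reductions are polynomial-time many-one reductions.

\begin{theorem}\label{thm:main}
Given $\calF$ and a rational $R$, it is NEXP-complete to decide whether $\drev(\calF)>R$. This remains true when every $\calF_i$ has support size $2$ and $R$ is the sum of the low values of the items.
\end{theorem}

An algorithm \emph{implements} a bundle-pricing for $\calF$ if, given $\calF$ and a valuation $v$, it returns the bundle that $v$ buys under that pricing. Since the time hierarchy theorems apply to NEXP, the following consequences need no complexity assumption.

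\begin{corollary}\label{cor:hard}
The following hold even for support size $2$.
\begin{enumerate}
\item Deciding whether $\drev(\calF)=\srev(\calF)$, and deciding whether $\drev(\calF)=\brev(\calF)$, are coNEXP-complete. In particular, neither problem is in $\mathrm{NP}\cup\mathrm{coNP}$.
\item No polynomial-time algorithm computes $\drev(\calF)$ or implements an optimal bundle-pricing.
\end{enumerate}
\end{corollary}

Finally, the dependence on $1/\eps$ in the first part of Theorem~\ref{thm:ptas} cannot be made polynomial.

\begin{theorem}\label{thm:strong}
Deciding whether $\drev(\calF)>R$ is strongly NP-hard for support size $2$. Unless $\mathrm{P}=\mathrm{NP}$, no algorithm running in time polynomial in $|\calF|$ and $1/\eps$ estimates $\drev(\calF)$ within a factor $1\pm\eps$, or implements a bundle-pricing with revenue at least $(1-\eps)\drev(\calF)$, on such instances.
\end{theorem}

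\subsection{Related Work}

For one item a posted price is optimal \cite{Mye}. For many items, Daskalakis, Deckelbaum and Tzamos \cite{DDT} proved that optimal lottery-pricing is \#P-hard, and Chen et al.\ \cite{CMPY} did the same for bundle-pricing. Liu, Liu and Wang \cite{LLW} recently proved \#P-hardness of both problems for i.i.d.\ values when the support size is part of the input. We know of no earlier lower bound beyond \#P for either problem. In contrast, for a unit-demand buyer the deterministic problem is NP-complete \cite{CDPSY}.

The work closest to our lower bound is \cite{CMPY}. We take from it the use of one very valuable special item, tuned so that selling everything at the low values nearly ties with a second solution. In \cite{CMPY} the second solution is an item pricing with a discount on the grand bundle, and \#P-hardness holds under the promise that the optimum has this form. Theorem~\ref{thm:main} does not carry that promise. Our second solution improves on such a pricing by exponentially many small discounts, and the hard task is to choose a largest compatible set of them.

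On the algorithmic side, Babaioff, Immorlica, Lucier and Weinberg \cite{BILW} showed that $\max\{\srev,\brev\}\ge\rev/6$, and the constant has since been improved (see, e.g., \cite{MS}). Cai and Huang \cite{CH} gave a polynomial-time approximation scheme for monotone hazard rate distributions, and Rubinstein \cite{Rub} gave one for the best partition mechanism. Kothari et al.\ \cite{KMSSW} approximate $\rev(\calF)$ in quasi-polynomial time when the values are i.i.d.\ or the supports have constant size.

Our scheme uses several known ideas: concentration of the truncated values \cite{BILW}, discounting prices to tolerate perturbations (see \cite{CHK,RW}), grouping similar items \cite{Rub,KMSSW}, and replacing the expensive part of a menu by single-item offers \cite{BGN,KMSSW}. The new step is Lemma~\ref{lem:merge}. It merges each group into a single item by choosing a random representative and size-biasing its value.

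\section{Preliminaries}\label{sec:prelim}

A \emph{menu} is a finite set of entries $(x,\pi)$ that includes $(0,0)$. Here $\pi$ is a real price, and $x\in\{0,1\}^n$ for bundle-pricings or $x\in[0,1]^n$ for lottery-pricings. A buyer with valuation $v$ picks an entry maximizing the utility $v\cdot x-\pi$, and breaks ties toward the higher price. For a random valuation $v$ we write $\rev(M;v)$ for the expected payment under the menu $M$.

Negative prices never help. If the least price is negative, raise all prices equally until it is $0$ and add $(0,0)$ again. No payment decreases, and the set of allocations is unchanged.

As in \cite{CMPY}, $\drev(\calF)$ is the value of the \emph{standard IP}. It has variables $x_v\in\{0,1\}^n$ and $\pi_v$ for each $v$ in the support of $\calF$, and maximizes $\E[\pi_v]$ subject to
\[
v\cdot x_v-\pi_v\ge0\quad\text{and}\quad v\cdot x_v-\pi_v\ge v\cdot x_{v'}-\pi_{v'}\qquad\text{for all }v,v'.
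\]
Its linear relaxation has value $\rev(\calF)$. One can guess all the $x_v$ and solve for the prices by linear programming in exponential time. So the problem in Theorem~\ref{thm:main} is in NEXP.

Section~\ref{sec:hard} uses another form of this program. Suppose item $i$ has values $a_i>0$ and $a_i+d_i$, where $d_i$ is a positive integer. Identify a valuation with its \emph{type}, the set $S$ of items with high value. For a vector such as $d$ we write $d(S)=\sum_{i\in S}d_i$. We abbreviate $S\cup\{i\}$ and $S\setminus\{i\}$ to $S+i$ and $S-i$. Let $T(S)$ and $u(S)$ be the bundle and utility of type $S$, and put $w(S)=d(S)-u(S)$. Call a solution \emph{regular} if $S\subseteq T(S)$ and $w(S)$ is an integer for every $S$.

\begin{lemma}\label{lem:regular}
If $S\subseteq T(S)$ for all $S$, then type $S$ pays $a(T(S))+w(S)$, and the constraints of the standard IP are
\begin{align}
w(S)&\le d(S),\label{eq:IR}\\
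w(S')&\le w(S)+d(S'\setminus T(S))\label{eq:IC}
\end{align}
for all $S,S'$. Every feasible solution that is not regular earns strictly less than some regular feasible solution with the same $T(\emptyset)$.
\end{lemma}

\begin{proof}
In general the constraints are $u(S)\ge0$ and $u(S')\ge u(S)+d(T(S)\cap S')-d(T(S)\cap S)$. The first claim follows by substitution. Adding an item of $S$ to $T(S)$ while keeping $u$ fixed preserves the constraints and raises the revenue, so we can achieve $S\subseteq T(S)$. For fixed $T$, (\ref{eq:IR}) and (\ref{eq:IC}) are shortest-path constraints with nonnegative integer lengths. They have a pointwise largest solution, and it is integral.
\end{proof}

\section{An Approximation Scheme for Product Distributions}\label{sec:ptas}

In this section we prove Theorem~\ref{thm:ptas} and Corollary~\ref{cor:menu}. Fix one of the two problems and let $\opt$ be its optimal revenue. Every operation below turns bundle-pricings into bundle-pricings, so one proof covers both. We assume that $1/\eps$ is a large integer and aim for revenue $(1-O(\eps))\opt$, with absolute constants in the $O(\cdot)$.

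Let $v\sim\calF$, and let $r_i=\max_{p}p\Pr[v_i\ge p]$ be attained at the price $\pi_i^*$. Items with $r_i=0$ are worthless and we delete them.

We first choose a unit of money. Let $\lambda$ be the first of $\srev(\calF),2\srev(\calF),4\srev(\calF),\dots$ for which $\sum_i\E\min(v_i,\lambda)\le8\lambda$. We claim that $\opt\ge\lambda$. This is clear if $\lambda=\srev(\calF)$. Otherwise $Q=\sum_i\min(v_i,\lambda/2)$ has mean above $4\lambda$ and variance at most $(\lambda/2)\E Q$. By Chebyshev's inequality the grand bundle then sells at price $\E Q/2$ with probability at least $1/2$, which proves the claim. After dividing all values by $\lambda$ we have
\begin{equation}\label{eq:norm}
\sum_i r_i\le1\le\opt,\qquad \sum_i\E\min(v_i,1)\le8,\qquad \sum_i\Pr[v_i\ge p]\le\frac1p\quad\text{for all }p>0.
\end{equation}

For a menu $M$, let $\bar x_i(M)$ be the largest $x_i$ among its entries. The \emph{extension} $M^+$ lets the buyer choose an entry of $M$ and also, separately for each $i$, add probability $1-\bar x_i(M)$ of item $i$ at price $(1-\bar x_i(M))\pi_i^*$. These choices do not interact, so the revenue of $M^+$ is
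\[
J(M;v,r)=\rev(M;v)+\sum_i r_i\,(1-\bar x_i(M)).
\]
We use the same formula for any random valuation and any nonnegative vector in place of $v$ and $r$, and put $J(v,r)=\sup_MJ(M;v,r)$. Nonnegative prices suffice in this supremum.

Let $\dist(v,v')$ be the minimum of $\E\|v-v'\|_1$ over all couplings; it satisfies the triangle inequality. Let $M_\eps$ be $M$ with all prices multiplied by $1-\eps$. The next lemma is standard.

\begin{lemma}\label{lem:nudge}
If $(x,\pi)\in M$ maximizes the utility of a valuation $v$, then a valuation $v'$ pays at least $(1-\eps)\pi-\|v-v'\|_1/\eps$ under $M_\eps$. Hence, for random valuations,
\[
J(M_\eps;v',r)\ge(1-\eps)J(M;v,r)-\dist(v,v')/\eps .
\]
\end{lemma}

\begin{proof}
Let $v'$ choose $(x',(1-\eps)\pi')$. Then $v\cdot(x-x')\ge\pi-\pi'$ and $v'\cdot(x'-x)\ge(1-\eps)(\pi'-\pi)$. Adding these gives $\eps(\pi-\pi')\le\|v-v'\|_1$.
\end{proof}

Put $\Lambda_0=81/\eps^4$, $\Lambda_1=3^{1/\eps}\Lambda_0$, $H=\Lambda_1/\eps$, and $v^\circ_i=v_i\one[v_i\le H]$. By (\ref{eq:norm}),
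\begin{equation}\label{eq:core}
\E\|v^\circ\|_1\le8+\ln H\le\eps H.
\end{equation}
The following lemma lets us optimize $J$ for the bounded valuation $v^\circ$. We prove it at the end of the section.

\begin{lemma}\label{lem:tail}
\emph{(i)} $J(v^\circ,r)\ge(1-4\eps)\opt$. \emph{(ii)} If $M$ has nonnegative prices, then $\rev(M^+;v)\ge J(M;v^\circ,r)-\eps$.
\end{lemma}

\subsection{Grouping the items}

For a number $t$ with $1/t$ a positive integer, define
\[
\zeta=\frac{\eps^2t}{H},\quad L=\frac H\zeta,\quad B=\frac{3H}{t},\quad \gamma=\frac{\eps^2}{LHB},\quad K=\frac B\gamma+\Big(1+\frac1\gamma\Big)^{L+2},\quad \tau=\frac{\eps^4}{(KH)^2}.
\]
Iterating $t\mapsto\tau$ from $t=1$ produces disjoint intervals $(\tau,t]$. By (\ref{eq:core}), one of the first $H/\eps^2$ of them satisfies $\sum_i\E\big[v^\circ_i\one[\tau<v_i^\circ\le t]\big]\le\eps^2$. Fix such an interval and its parameters. They come from a finite list that depends only on $\eps$.

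Call a coordinate of $v^\circ$ \emph{large} if it exceeds $t$. The expected number of large coordinates is at most $H/t$. Obtain $\tilde v$ from $v^\circ$ by setting the coordinates in $(\tau,t]$ to $0$ and rounding the large ones down to multiples of $\zeta$. Define independent random variables $b_i^0$ and $s_i^0$ as follows.
\begin{itemize}
\item $b_i^0$ is distributed as $\tilde v_i\one[v_i^\circ>t]$. Let $p_{il}=\Pr[b_i^0=l\zeta]$ for $l\in[L]$.
\item $s_i^0\in[0,\tau]$ is distributed as $\tilde v_i$ conditioned on $v^\circ_i\le t$, and is $0$ if that event is impossible. Let $\mu_i=\E s_i^0$.
\end{itemize}
The variable that equals $b_i^0$ when $b_i^0>0$, and $s_i^0$ otherwise, is distributed as $\tilde v_i$. Therefore
\begin{equation}\label{eq:split}
\dist(v^\circ,s^0+b^0)\le\eps^2+(\zeta+\tau)H/t\le3\eps^2,\qquad\text{and so}\qquad \E\|s^0+b^0\|_1\le H.
\end{equation}

The \emph{profile} of item $i$ is $\theta_i=(p_{i1},\dots,p_{iL},\mu_i,r_i)$, and its \emph{mass} is $m_i=\|\theta_i\|_1>0$. The total mass is at most $H/t+H+1\le B$. The \emph{class} of $i$ is the vector $\theta_i/m_i$ with every coordinate rounded down to a multiple of $\gamma$.

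Make each item of mass above $\gamma$ a group by itself. Pack the other items of each class greedily into groups of mass at most $2\gamma$, so that at most one group per class has mass below $\gamma$. This gives at most $K$ groups $G_j$. Write
\[
(P_{j1},\dots,P_{jL},a_j,R_j)=m(G_j)\cdot(\text{the class of }G_j),\qquad \nu_i=m_i/m(G_j)\quad\text{for }i\in G_j.
\]
Each coordinate of $\nu_i(P_{j1},\dots,P_{jL},a_j,R_j)$ is at most the corresponding coordinate of $\theta_i$, and within $\gamma m_i$ of it. If $a_j<\eps^2/K$, we reset $a_j$ to $0$. Put $P_j=\sum_lP_{jl}$. Then $P_j\le1$, and $P_j\le2\gamma$ unless $G_j$ is a singleton.

We now define an idealized instance from the following independent variables.
\begin{itemize}
\item $Y_j$ equals $l\zeta$ with probability $P_{jl}$ for each $l\in[L]$, and $0$ otherwise.
\item $I_j\in G_j$, the \emph{representative} of group $j$, equals $i$ with probability $\nu_i$.
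\item $s_i$, for $i\in G_j$, is $s_i^0$ multiplied by a constant in $[0,1]$ chosen so that $\E s_i=\nu_ia_j$.
\end{itemize}
Let $b=\sum_jY_je_{I_j}$, where $e_i$ is the $i$th unit vector. Let $v'=s+b$, and let $r_i'=\nu_iR_j$ for $i\in G_j$. The \emph{merged instance} has one item for each group, with value $y_j=a_j+Y_j$. Since $s(G_j)$ has mean $a_j$ and variance at most $\tau a_j$, and $\sum_ja_j\le H$,
\begin{equation}\label{eq:conc}
\sum_j\E|s(G_j)-a_j|\le\sqrt{K\tau H}\le\eps^2 .
\end{equation}

\begin{lemma}\label{lem:close}
We have $\dist(v^\circ,v')\le10\eps^2$ and $\E\|v'\|_1^2\le2H^2$. Also $r'\le r$ and $\|r-r'\|_1\le\eps^2$.
\end{lemma}

\begin{proof}
The claims on $r'$ follow from $\gamma B\le\eps^2$. Similarly $\E\|s^0-s\|_1\le\gamma B+\eps^2\le2\eps^2$. Next lower each probability $p_{il}$ to $\nu_iP_{jl}$, moving the difference to the value $0$. This turns $b^0$ into a vector $b^1$ with independent coordinates, and $\dist(b^0,b^1)\le LH\gamma B=\eps^2$.

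On a singleton group, $b^1$ and $b$ have the same distribution. On any other group $G_j$, the restriction of $b^1$ equals $l\zeta e_i$ with probability at most $\nu_iP_{jl}$, which is the corresponding probability for $b$. So the two restrictions can be coupled to agree whenever that of $b^1$ has exactly one nonzero coordinate. The remaining outcomes contribute at most $HP_j^2$ to $\E\, b^1(G_j)$. They contribute the same amount to $\E\, b(G_j)$, because the two means are equal. Summing over these groups gives $\dist(b^1,b)\le2H\cdot2\gamma B\le4\eps^2$. With (\ref{eq:split}) this proves the first bound.

Finally, $\|v'\|_1=\sum_is_i+\sum_jY_j$ has mean at most $H$ and is a sum of independent terms in $[0,H]$. Its variance is therefore at most $H^2$.
\end{proof}

\subsection{Merging each group into one item}

By (\ref{eq:conc}), a menu for the merged instance can be used on the original items with little loss. The converse is harder. A large menu may allocate exactly those items whose small values happen to be high, so concentration for each fixed bundle does not help. We let the representative stand for its whole group and size-bias its small value. The representative is then allocated as often as a typical unit of small value is, while the distribution of the whole valuation barely changes.

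\begin{lemma}\label{lem:merge}
$J(y,R)\ge(1-\eps)J(v',r')-O(\eps)$.
\end{lemma}

\begin{proof}
Let $M$ be a menu on the $n$ items with nonnegative prices. Let $x(z)$ and $u(z)$ be the allocation and utility of a valuation $z$ under $M$. Given $I=(I_j)_j$ and $s$, define a menu $M^{I,s}$ for the merged instance by replacing each $(x,\pi)\in M$ with
\[
\Big((x_{I_j})_j,\ \ \pi-\sum_{i\notin\{I_1,I_2,\dots\}}s_ix_i+\sum_ja_jx_{I_j}\Big).
\]
This random menu contains $(0,0)$ and is independent of $y$. Moreover,
\begin{equation}\label{eq:bonus}
\E\sum_jR_j\big(1-\bar x_j(M^{I,s})\big)=\sum_ir_i'\big(1-\bar x_i(M)\big).
\end{equation}

For each $i$ with $\E s_i>0$, draw an independent $\hat s_i$ with $\Pr[\hat s_i=\sigma]=\sigma\Pr[s_i=\sigma]/\E s_i$. Let $Z=\{j:Y_j=0,\ a_j>0\}$. Obtain $\tilde s$ from $s$ by replacing $s_{I_j}$ with $\hat s_{I_j}$ for every $j\in Z$. Put $z=\tilde s+b$ and $y'_j=a_j+z_{I_j}$. Then $\|y'-y\|_1\le K\tau\le\eps^2$.

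The utility of $y'$ for the image of $(x,\pi)$ is exactly $z\cdot x-\pi$. So the image of the entry chosen by $z$ maximizes the utility of $y'$. Its price is
\[
\Pi=\sum_jy_j'\,x_{I_j}(z)-u(z)\ \ge\ b\cdot x(z)+\sum_{j\in Z}a_j\,x_{I_j}(z)-u(z).
\]

Condition on $b$. This determines $Z$, and the groups remain independent. For $j\notin Z$, the vectors $\tilde s$ and $s$ agree on $G_j$. For $j\in Z$, an item $i\in G_j$ and a vector $\sigma$ indexed by $G_j$,
\[
\Pr\big[I_j=i,\ \tilde s|_{G_j}=\sigma \,\big|\, b\big]=\nu_i\cdot\frac{\sigma_i}{\nu_ia_j}\Pr\big[s|_{G_j}=\sigma\big]=\frac{\sigma_i}{a_j}\Pr\big[s|_{G_j}=\sigma\big].
\]
It follows that $\E\,\Pi\ge\E[D\phi]$, where
\[
D=\prod_{j\in Z}\frac{s(G_j)}{a_j},\qquad
\phi=b\cdot x(v')+\sum_{j\in Z}\frac{a_j}{s(G_j)}\sum_{i\in G_j}s_i\,x_i(v')-u(v'),
\]
and a summand with $s(G_j)=0$ is read as $0$.

Given $b$, the factors of $D$ are independent, with mean $1$ and variance at most $\tau/a_j\le\tau K/\eps^2$. Hence
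\[
\E(D-1)^2\le(1+\tau K/\eps^2)^K-1\le2\eps^2/H^2 .
\]
Since $0\le u(v')\le\|v'\|_1$, we have $|\phi|\le\|v'\|_1+H$, and Lemma~\ref{lem:close} gives $\E\phi^2\le9H^2$. By Cauchy--Schwarz, $\E[D\phi]\ge\E\phi-5\eps$.

The payment of $v'$ under $M$ is $b\cdot x(v')+s\cdot x(v')-u(v')$. Comparing it with $\phi$ group by group,
\[
\rev(M;v')-\E\phi\le\sum_j\E|s(G_j)-a_j|+\sum_jP_ja_j\le\eps^2+2\gamma H+K\tau\le4\eps^2 .
\]
Here we used (\ref{eq:conc}), the bound $a_j\le\tau$ for singletons, and $P_j\le2\gamma$ for other groups.

Thus $\E\,\Pi\ge\rev(M;v')-O(\eps)$. By Lemma~\ref{lem:nudge}, $y$ pays at least $(1-\eps)\Pi-\eps$ under $(M^{I,s})_\eps$. Together with (\ref{eq:bonus}), this shows that the average of $J((M^{I,s})_\eps;y,R)$ over $I$ and $s$ is at least $(1-\eps)J(M;v',r')-O(\eps)$. Some choice of $I$ and $s$ attains the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
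Lemmas~\ref{lem:tail}(i), \ref{lem:nudge}, \ref{lem:close} and \ref{lem:merge}, with $\opt\ge1$, give $J(y,R)\ge(1-O(\eps))\opt$.

The merged instance has at most $K$ items and $(L+1)^K$ valuations. To maximize $J(\cdot;y,R)$, add variables $\bar x_j$ with constraints $\bar x_j\ge x_{y,j}$ to the standard program, and add $\sum_jR_j(1-\bar x_j)$ to its objective. For lotteries this is a linear program whose dimensions depend only on $\eps$. For bundles, we try all allocations and solve a linear program for the prices. We obtain an optimal menu with at most $(L+1)^K+2$ entries and nonnegative prices.

Turn it into a menu $M$ on the original items by giving every item of $G_j$ the allocation of item $j$. A buyer's choice from $M$ depends only on the total value of each group. By Lemma~\ref{lem:close} and (\ref{eq:conc}), the vector $(v^\circ(G_j))_j$ is within distance $11\eps^2$ of $y$. Also $r(G_j)\ge R_j$. So Lemmas~\ref{lem:nudge} and \ref{lem:tail}(ii) give
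\[
\opt\ge\rev\big((M_\eps)^+;v\big)\ge(1-\eps)J(y,R)-O(\eps)\ge(1-O(\eps))\opt .
\]
We output $(M_\eps)^+$ and the estimate $J(y,R)$, in the original unit of money. Every step takes time $f(\eps)|\calF|^{O(1)}$. For bundles, $\bar x_i(M)\in\{0,1\}$, so the extension sells separately exactly those items that appear in no bundle of $M$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:menu}]
We use two results from \cite{BGN} on arbitrary product distributions. First, $\rev$ is the supremum of the revenues of finite menus (their Theorem~1.1). Second, for some function $d(\eps)$, the supremum revenue of menus with at most $n^{d(\eps)}$ nonzero entries is at least $(1-\eps)\srev$ (their Theorem~1.3).

Suppose first that $\calF$ has finite support. Rationality of the data was used above only for the running time. So there is a menu $M$, of size bounded in terms of $\eps$, with $J(M;v,r)\ge(1-\eps)\rev(\calF)$. Apply the second result to the values $(1-\bar x_i(M))v_i$. It gives a menu $M'$ of polynomial size that earns at least $(1-2\eps)\sum_ir_i(1-\bar x_i(M))$ from them. For all $(x,\pi)\in M$ and $(x',\pi')\in M'$, offer the allocation $(x_i+(1-\bar x_i(M))x_i')_i$ at price $\pi+\pi'$. The two revenues add, and the size is as required.

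In general, let $v_i^\Lambda$ be $v_i$ rounded down to a multiple of $1/\Lambda$ if $v_i\le\Lambda$, and $0$ otherwise. Fix $\calF$ and $\eps$ and let $\Lambda\to\infty$. All $r_i$ are finite, so the event that some $v_i$ exceeds $\Lambda$ has probability $O(1/\Lambda)$. By independence it contributes $O((\log\Lambda)/\Lambda)$ to $\E\|v^\Lambda\|_1$. Outside this event, $\|v-v^\Lambda\|_1\le n/\Lambda$. For menus with nonnegative prices, Lemma~\ref{lem:nudge} now gives
\[
\rev(M_\eps;v^\Lambda)\ge(1-\eps)\rev(M;v)-o(1),\qquad \rev(M_\eps;v)\ge(1-\eps)\rev(M;v^\Lambda)-o(1).
\]
The first inequality holds for each fixed $M$, and the second holds uniformly in $M$. By the first inequality and the first result of \cite{BGN}, the optimal revenue for $v^\Lambda$ is at least $(1-O(\eps))\rev(\calF)$ for large $\Lambda$. By the second inequality, a small menu for $v^\Lambda$ transfers back to $v$.
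\end{proof}

It remains to deal with the values above $H$. The estimate for non-maximal coordinates below follows \cite{CDW}.

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
For (ii), payments agree when $v=v^\circ$. Otherwise $v$ pays at least $0$ and $v^\circ$ pays at most $\|v^\circ\|_1$. By (\ref{eq:norm}) and (\ref{eq:core}), the loss is at most $\sum_i\Pr[v_i>H]\sum_{j\ne i}\E v_j^\circ\le\eps$.

For (i), take an optimal menu with nonnegative prices, and let $\pi=\pi(v)$ be the payment. We have $\int_0^\infty\Pr[\pi>\Lambda]\,d\Lambda=\opt$ and $\ln(\Lambda_1/\Lambda_0)>1/\eps$. So some $\Lambda\in[\Lambda_0,\Lambda_1]$ has $\Lambda\Pr[\pi>\Lambda]\le\eps\,\opt$. Let $M$ consist of the entries of price at most $\Lambda$, and write $\bar x_i=\bar x_i(M)$. Then
\begin{equation}\label{eq:cheap}
\rev(M;v^\circ)\ge\rev(M;v)-\Lambda/H\ge\E\big[\pi\one[\pi\le\Lambda]\big]-\eps .
\end{equation}
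Let $W=\|v\|_1-\max_iv_i$. We claim that
\begin{equation}\label{eq:expensive}
\E\big[\pi\one[\pi>\Lambda]\big]\le\sum_ir_i(1-\bar x_i)+\E\big[(\Lambda+W)\one[\pi>\Lambda]\big].
\end{equation}
Fix $i$ and all coordinates other than $v_i$. Let $t_1<t_2<\cdots$ be the values of $v_i$ for which $\pi>\Lambda$ and $i$ is the first index of a largest coordinate. At $v_i=t_l$, let $\xi_l$ be the allocation of item $i$, and let $c_l$ be the payment minus the value received from the other items. Thus $\pi\le c_l+W$. The constraints between these valuations give $\xi_{l-1}\le\xi_l$ and $c_l\le c_{l-1}+t_l(\xi_l-\xi_{l-1})$. Comparing with an entry of $M$ that attains $\bar x_i$ gives $c_l\le\Lambda+t_l(\xi_l-\bar x_i)$.

Put $\xi_0'=\bar x_i$ and $\xi_l'=\max(\xi_l,\bar x_i)$. Use the second bound on $c_l$ when $l=1$ or $\xi_{l-1}\le\bar x_i$, and the first otherwise. By induction,
\[
c_l\le\Lambda+\sum_{j\le l}t_j(\xi_j'-\xi_{j-1}').
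\]
Since $t_j\Pr[v_i\ge t_j]\le r_i$, the last sum contributes at most $r_i(1-\bar x_i)$ in expectation over $v_i$. Averaging over the other coordinates and summing over $i$ proves (\ref{eq:expensive}).

Now let $Q=\sum_j\min(v_j,1/\eps)$. By (\ref{eq:norm}) its mean is at most $8/\eps$ and its variance at most $8/\eps^2$. Cauchy--Schwarz gives $\E[Q\one[\pi>\Lambda]]\le(9/\eps)\sqrt{\opt/\Lambda_0}\le\eps\,\opt$. Moreover,
\[
W\le Q+\sum_jv_j\,\one[\,v_j>1/\eps\text{ and }v_i\ge v_j\text{ for some }i\ne j\,].
\]
Given $v_j$, some other coordinate reaches $v_j$ with probability at most $1/v_j$. So the last sum has mean at most $\sum_j\Pr[v_j>1/\eps]\le\eps$. The final term of (\ref{eq:expensive}) is therefore at most $3\eps\,\opt$. Combining this with (\ref{eq:cheap}) gives $J(M;v^\circ,r)\ge(1-4\eps)\opt$.
\end{proof}

\section{Hardness of Optimal Bundle-Pricing}\label{sec:hard}

In this section we prove Theorems~\ref{thm:main} and \ref{thm:strong} and Corollary~\ref{cor:hard} with a single reduction. The notation is independent of Section~\ref{sec:ptas}.

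We reduce from the following problem, which we call TRI. The input is a graph $\Gamma$ whose vertices are partitioned into four independent sets $V_1,\dots,V_4$, and an integer $K$ with $1\le K\le|E(\Gamma)|$. The question is whether $\tf(\Gamma)\ge K$, where $\tf(\Gamma)$ is the largest size of a triangle-free set of edges.

In the \emph{explicit} version the graph is listed. In the \emph{succinct} version each $V_j$ is a copy of $\{0,1\}^m$, adjacency is given by a Boolean circuit, and the number of edges between each pair of parts is supplied with the input.

\subsection{Hardness of TRI}

3SAT is NP-complete. It becomes NEXP-complete when the numbers of variables and clauses are given in binary and a circuit computes each clause from its index \cite{PY}, \cite[Chapter~20]{Pap}. The next lemma combines standard reductions.

\begin{lemma}\label{lem:tri}
Explicit TRI is NP-hard, and succinct TRI is NEXP-hard.
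\end{lemma}

\begin{proof}
Take a formula with $n_1$ variables and $n_2$ clauses. Form the usual graph $\Gamma_0$: an edge between the two literals of each variable, a triangle for each clause, and an edge from each corner of a triangle to its literal. It has $n_3=n_1+6n_2$ edges. It has a vertex cover of size $n_1+2n_2$ if and only if the formula is satisfiable \cite{GJ}.

Subdivide every edge twice to get $\Gamma_1$. This graph has no triangles, and its minimum vertex cover is larger by exactly $n_3$ \cite{Pol}. Put the old vertices in $V_1$. Put the two new vertices of each edge in $V_2$ and $V_3$, one in each. Obtain $\Gamma$ by adding a vertex in $V_4$ adjacent to all vertices of $\Gamma_1$.

The triangles of $\Gamma$ consist of this apex and an edge of $\Gamma_1$. Deleting the edges from the apex to a vertex cover destroys them all. Conversely, given a set of edges meeting every triangle, choosing an endpoint other than the apex from each gives a vertex cover of $\Gamma_1$. So the formula is satisfiable if and only if $\tf(\Gamma)\ge K$, where $K=|E(\Gamma)|-(n_1+2n_2+n_3)$.

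There are $2n_1+3n_2$ edges between $V_1$ and $V_4$, and $n_3$ between each other pair of parts. For the succinct version, name the vertices by indices of variables and clauses together with tags of constant length, and leave unused names isolated. Adjacency can then be decided with a constant number of evaluations of the clause circuit.
\end{proof}

\subsection{Encoding the graph by weights}

For $c\in\{1,2,3\}$, give \emph{color} $c$ to the edges between $V_c$ and $V_4$ and to the edges between the other two parts. Write $c(e)$ for the color of $e$. The edges of any triangle have distinct colors.

We assign to each vertex a \emph{code}, a set of $m$ \emph{code elements}. Distinct vertices get distinct codes, and vertices in different parts get disjoint codes. In the explicit version, $m=1$ and each vertex is its own code element. In the succinct version, the code of $x\in V_j$ is $\{(j,i,x_i):i\in[m]\}$.

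Let $A$ consist of the code elements and three \emph{markers} $\mu_1,\mu_2,\mu_3$. The \emph{address} $X_e\subseteq A$ of an edge $e$ consists of the codes of its endpoints and the marker $\mu_{c(e)}$. Addresses are distinct and have size $2m+1$. The \emph{level} of $X\subseteq A$ is
\[
\lev(X)=\begin{cases}3&\text{if }|X|\ge2m+2,\\ c(e)&\text{if }X=X_e\text{ for an edge }e,\\ 0&\text{otherwise.}\end{cases}
\]
Note that $\lev(X)\ge c(e)$ whenever $X\supseteq X_e$. Put
\[
g=12m+19,\qquad \kappa=4g+6,\qquad h=4g+8.
\]

We store the levels in a subset-sum equation. Writing a circuit into the digits of a subset sum is standard. What needs care is part (c) below, since such probabilities are \#P-hard to compute in general.

\begin{lemma}\label{lem:encode}
In either version one can compute in polynomial time a set $B$ disjoint from $A$, integers $b_i\ge1$ for $i\in A\cup B$ and $o_i\ge0$ for $i\in B$, an element $y_0\in B$ with $b_{y_0}=1$, and integers $t>b(A)$ and $s\le|B|$, with the following properties.
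\begin{enumerate}
\item[(a)] If $X\subseteq A$, $Y\subseteq B$ and $b(X\cup Y)=t$, then $o(Y)=2^{\lev(X)+1}-2$.
\item[(b)] For each $X\subseteq A$ with $|X|\le h$ there is $Y(X)\subseteq B$ with $y_0\in Y(X)$, $|Y(X)|\le s$ and $b(X\cup Y(X))=t$.
\item[(c)] Let $S\subseteq A\cup B$ contain each element independently with a given rational probability. Suppose all code elements have the same probability, and so do all elements of $B$. Then $\Pr[b(S)>t]$ and $\Pr[b(S)=t,\ \lev(S\cap A)=l]$, for $0\le l\le3$, are computable in polynomial time.
\end{enumerate}
In the explicit version, $s=2$ and all these integers are polynomially bounded.
\end{lemma}

\begin{proof}
\emph{Explicit version.} Here $h$ is a constant. Identify $A$ with $\{1,\dots,|A|\}$ and put
\[
Q=|A|^{h+1}+1,\qquad b_i=2\sum_{l=0}^hi^lQ^l\quad(i\in A),\qquad t=3b(A)+1.
\]
The base-$Q$ digits of $b(X)/2$ are $|X|$ and the first $h$ power sums of $X$. By Newton's identities, $b(X')=b(X)$ and $|X|\le h$ imply $X'=X$.

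Let $B$ consist of $y_0$, with $o_{y_0}=0$, and one element $y_X$ for each $X$ with $|X|\le h$. Give $y_X$ the weight $b_{y_X}=t-1-b(X)$ and the offset $o_{y_X}=2^{\lev(X)+1}-2$. A set of weight $t$ contains $y_0$ by parity. It contains exactly one $y_X$, since with none it is too light and with two it is too heavy. So the sets of weight $t$ are exactly the sets $X\cup\{y_0,y_X\}$. This proves (a) and (b). Part (c) follows by listing these sets and by dynamic programming over the total weight.

\emph{Succinct version.} Take a polynomial-size circuit of AND and NOT gates that computes the bits $\one[\lev(X)\ge c]$, for $c=1,2,3$, from the bits $\one[i\in X]$. We simulate it with adders. An adder has three inputs and two new output wires, which hold the parity and the majority of the inputs. Its inputs may be $0$, bits $\one[i\in X]$, earlier wires, or negations of earlier wires.

Introduce one free wire $r$, and represent each bit $f$ of the circuit by $f\oplus r$. An input bit is masked by an adder on $(\one[i\in X],r,0)$. Negation needs no adder. An AND gate uses the identity
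\[
(f_1\wedge f_2)\oplus r=\mathrm{Maj}(f_1\oplus r,\ f_2\oplus r,\ r).
\]
Each of the three outputs is unmasked by an adder on $(f\oplus r,r,0)$. If $r$ is uniform and independent of $X$, then every input of every adder is $0$, or some $\one[i\in X]$, or has mean $1/2$.

Let $B$ consist of $y_0$ and two elements $y^+,y^-$ for each wire $y$. Given $S\subseteq A\cup B$, put $X=S\cap A$, read the wire $y$ as $\one[y^+\in S]$, and read its negation as $\one[y^-\in S]$. List affine forms $f_1(S),\dots,f_J(S)$ in the following order:
\begin{enumerate}
\item for each wire $y$, the form $\one[y^+\in S]+\one[y^-\in S]-1$;
\item for each adder in topological order, with parity wire $y$ and majority wire $z$, the sum of its three inputs plus $\one[y^-\in S]+2\cdot\one[z^-\in S]-3$;
\item the form $\one[y_0\in S]-1$.
\end{enumerate}
Define $b$ and $t$ by $b(S)-t=\sum_j4^{J-j}f_j(S)$. All $b_i$ are positive, and $b_{y_0}=1$. Since $|f_j|\le3$, the sign of $b(S)-t$ is the sign of the first nonzero form. In particular $b(A)<t$. Also $b(S)=t$ if and only if $y_0\in S$ and $S$ describes a correct computation on $X$ for some value of $r$. Set $o_{y^+}=2^c$ when $y$ is the $c$th unmasked output, and let all other offsets be $0$. Then (a) and (b) hold with $s=|B|$.

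For (c), we sum over the position of the first nonzero form. The forms of the first kind are independent and have explicit distributions. Given that they all vanish, the wires are independent uniform bits, independent of $X$. The form of an adder is then the sum $\Sigma$ of its inputs minus a fresh uniform element of $\{0,1,2,3\}$. Whatever $X$ and the earlier wires are, it vanishes with probability $1/4$ and is positive with probability $\Sigma/4$.

Hence conditioning on the vanishing of earlier forms does not change the distribution of $(X,r)$, and under this conditioning $\E\Sigma$ is known by the masking. The last form is never positive. This computes $\Pr[b(S)>t]$. It also computes $\Pr[b(S)=t]$ and shows that this event is independent of $X$. Finally, the distribution of $\lev(X)$ is determined by the distribution of $|X|$ and the number of edges of each color, since $\Pr[X=X_e]$ depends only on $c(e)$.
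\end{proof}

\subsection{The Reduction}

The \emph{ordinary} items form the set $N=A\cup B\cup C\cup\{k\}$, where $C=\{1,2,3\}$ is a set of three new \emph{color items} and $k$ is a new \emph{key}. Let $n=|N|$ and $D=o(B)+28$. Item $i\in N$ has values $a_i$ and $a_i+d_i$. It is high with probability $p_i$, where $p_i/(1-p_i)=\delta^{\lambda_i}$. The parameters are as follows.
\[
\begin{array}{l|ccc}
\text{item }i&a_i&d_i&\lambda_i\\ \hline
\text{code element}&1&Db_i&4\\
\text{marker }\mu_c&1&Db_i&4+c\\
\text{element of }B&1&Db_i+o_i&h\\
\text{color item }c&\rho\,(2^c+\eta_c)&2^c&g+2\\
\text{key }k&\delta^{g+1}&13&2g+4
\end{array}
\]
Here
\[
\delta=\frac1{1000\,d(N)\,n^{h+1}},\qquad \rho=\delta^{g+2},\qquad \eta_c=\delta^{4m+15-c}.
\]

Put $\alpha=Dt+27$. Call $S\subseteq N$ \emph{winning} if $d(S)\ge\alpha$, and \emph{losing} otherwise. Extend $b$ and $o$ to $N$ by zeros. By the choice of $D$, the set $S$ wins if $b(S)>t$ and loses if $b(S)<t$. In particular, every winning set meets $B$. By Lemma~\ref{lem:encode}(a), when $b(S)=t$,
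\begin{equation}\label{eq:win}
S\text{ wins}\iff d\big(S\cap(C+k)\big)+2^{\lev(S\cap A)+1}-2\ge27 .
\end{equation}
As $d(C+k)=27$, every set containing $C+k$ with $b(S)\ge t$ wins. Hence $\alpha\le d(N)$.

Let $S$ be the random set of high ordinary items, and define
\[
P_0=\Pr[S=\emptyset],\qquad P_-=\Pr[S\text{ loses}],\qquad \Psi=\E[d(S)-a(N\setminus S)],\qquad \gamma=P_0\delta^\kappa .
\]
All four are computable in polynomial time; for $P_-$ use Lemma~\ref{lem:encode}(c) and (\ref{eq:win}). We have $P_-\ge P_0\ge1-n\delta\ge1-1/(1000\alpha)$ and $|\Psi|\le n$.

There is one more item, the \emph{special item} $*$. Put $\ell=h+s+4$ and $q=\delta^{h\ell+1}$. The special item has value $\sigma$ with probability $q$, and value $\sigma+\alpha$ otherwise. To define $\sigma$, solve
\begin{equation}\label{eq:sigma}
q\sigma P_-=(1-q)\alpha+q\Psi+q\gamma\theta
\end{equation}
with $\theta=K-1/2$, and round the solution to the nearest multiple of $\delta^{\kappa+1}$. Then (\ref{eq:sigma}) holds for some $\theta\in[K-0.6,\,K-0.4]$, which we fix. Since $K\le|E(\Gamma)|\le n^{2m+1}<1/\delta$, we have $0<\gamma\theta\le1$, and so
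\begin{equation}\label{eq:qsigma}
1\le(1-q)\alpha-qn\le q\sigma\le2\alpha .
\end{equation}

This defines $\calF$. Let $R=a(N)+\sigma$ be the sum of the low values. The construction takes polynomial time. In the explicit version $h$ and $\ell$ are constants, so $R$ and all values and probabilities are ratios of polynomially bounded integers.

\subsection{Plan of the Proof}

The seller can earn $R$ by selling everything to everyone. To earn more, the seller must charge about $R+\alpha$ for the grand bundle and still sell it to the small winning sets when the special item is low. This is possible only if a type $S$ receives a low-valued item $i$ just when $i$ cannot turn a small losing superset of $S$ into a winning one.

By the choice of weights, the only such sales that matter give color item $c(e)$ to type $X_e+k$, for an edge $e$. Each is worth one unit, namely $q\gamma$. The unit is a thin margin, since the sale also obliges the seller to leave utility to other types.

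Now suppose these sales are made for all three edges of a triangle, and let $U$ be the union of their addresses. To recover the utility left to the types $U+k+c$, the seller must sell all three color items to $U+k$. But $d(C)=14$ exceeds $d_k=13$, so type $U\cup C$ would then get positive utility from that bundle. Either way the loss is far more than all the units together. So the best choice is a largest triangle-free set of edges, and $\sigma$ is tuned so that $K$ units are needed to beat $R$.

Section~\ref{sec:two} constructs this solution, Section~\ref{sec:upper} proves the matching upper bound, and Section~\ref{sec:finish} combines them.

\subsection{Notation and two solutions}\label{sec:two}

For $S\subseteq N$ put $\omega(S)=\delta^{\lambda(S)}$, so that $S$ has probability $P_0\,\omega(S)$. For $X\subseteq A$, $c\in C$ and an edge $e$, the table gives
\begin{equation}\label{eq:weights}
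\begin{gathered}
\omega(X+k+c)=\omega(X\cup C)=\rho^3\omega(X),\qquad \omega(X+k)\,a_c=\rho^3\omega(X)(d_c+\eta_c),\\
\omega(X_e)\,\eta_{c(e)}=\delta^g,\qquad \rho^3\delta^g=\delta^\kappa .
\end{gathered}
\end{equation}
Let $\xi=3n^h\delta$, so that $n\,d(N)\,\xi=3/1000$. Since $\lambda(S)\ge|S|$ and $n\delta\le1$, for $0\le j<h$ we have
\begin{equation}\label{eq:rare}
\sum_{S:\,\lambda(S)>j}\omega(S)\le(n\delta)^{j+1}\sum_Sn^{-|S|}\le\xi\,\delta^j .
\end{equation}
Call $S$ \emph{rare} if $\lambda(S)>\kappa$. Sets that meet $B$, and hence all winning sets, are rare.

A regular solution has two \emph{layers}: the types in which the special item is high, and those in which it is low. Ignoring the special item, each layer is a pair $(T,w)$ on the subsets of $N$ that satisfies $S\subseteq T(S)\subseteq N$ and (\ref{eq:IC}). The low layer also satisfies (\ref{eq:IR}). For a layer put $\Phi=\E[w(S)-a(N\setminus T(S))]$, and write $\Phi^+$ and $\Phi^-$ for the high and low layers. Let $z(S)\in\{0,1\}$ indicate whether the low-layer type $S$ receives the special item. By Lemma~\ref{lem:regular}, the revenue is $R+\Delta$, where
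\begin{equation}\label{eq:Delta}
\Delta=(1-q)\Phi^++q\Phi^--q\sigma\Pr[z(S)=0].
\end{equation}
The \emph{gain} of the low layer is
\[
G=\sum_{S\subseteq N}\omega(S)\big(a(T(S)\setminus S)-u(S)\big),\qquad\text{so that}\qquad \Phi^-=\Psi+P_0G .
\]

\emph{Solution 1} sells the grand bundle to every type at price $R$. It has $\Delta=0$.

\emph{Solution 2} is built from a triangle-free set $F$ of $\tf(\Gamma)$ edges. For $X\subseteq A$ let
\[
\col(X)=\{c(e):e\in F,\ X_e\subseteq X\}.
\]
Let $C_X=\col(X)$ if $\col(X)\ne C$, and $C_X=\emptyset$ otherwise. Thus $d(C_X)\le12$. The bundles are as follows.
\begin{enumerate}
\item All high-layer types and all winning low-layer types get the grand bundle, with $w=\alpha$.
\item A losing low-layer type $S$ with $k\notin S$ gets $T(S)=S$, with $w(S)=d(S)$.
\item A losing low-layer type $S$ with $k\in S$ gets $T(S)=S\cup C_X$, with $w(S)=d(S\setminus C_X)$. Here $X\subseteq S\cap A$ minimizes $d(S\setminus C_X)$. If $S\cap C=\emptyset$, all choices tie and we take $X=S\cap A$.
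\end{enumerate}

\begin{lemma}\label{lem:complete}
Solution 2 is feasible, and it has $\Delta\ge q\gamma\,(\tf(\Gamma)-0.1-\theta)$.
\end{lemma}

\begin{proof}
We first show that if $Z$ wins and contains $X_e+k$, then $Z-c(e)$ wins. This is clear if $b(Z)>t$. If $b(Z)=t$, put $l=\lev(Z\cap A)\ge c(e)$. For sets containing $k$, condition (\ref{eq:win}) reads $d(C\setminus Z)\le2^{l+1}-2$, that is, $C\setminus Z\subseteq\{1,\dots,l\}$. Removing $c(e)$ preserves this. Consequently, if $Z$ wins and contains $X+k$, then $Z\setminus C_X$ wins.

Constraint (\ref{eq:IR}) is immediate. Since $w\le\alpha$ everywhere, (\ref{eq:IC}) holds when $S$ is in case~1. In case~2 its right side is $d(S\cup S')\ge d(S')\ge w(S')$. In case~3 its right side is $d((S\cup S')\setminus C_X)$, and we distinguish three possibilities for $S'$.
\begin{itemize}
\item If $S'$ contains the special item or wins, the right side is at least $\alpha$. For winning $S'$ this uses the previous paragraph.
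\item If $S'$ loses and contains $X+k$, the right side is at least $d(S'\setminus C_X)\ge w(S')$.
\item Otherwise $S\setminus S'$ contains an item $i$ of $X+k$, and $d_i\ge13>d(C_X)$. So the right side is at least $d(S')\ge w(S')$.
\end{itemize}

Next we bound $G$. A losing type with positive utility contains $k$ and a color item. If it contains two color items or meets $B$, it is rare. So every type with positive utility is rare or has the form $X+k+c$. Also $u(X+k+c)\le d_c\one[c\in\col(X)]$. Counting only the sales to the types $X+k$, we get from (\ref{eq:weights}) and (\ref{eq:rare})
\[
G\ge-d(N)\,\xi\delta^\kappa+\rho^3\sum_{X\subseteq A}\omega(X)\Big(\sum_{c\in C_X}\eta_c-14\cdot\one[\col(X)=C]\Big).
\]
Each $e\in F$ has $C_{X_e}=\{c(e)\}$ and so contributes $\delta^\kappa$.

If $\col(X)=C$, then $X$ contains the addresses of three edges of $F$ with distinct colors. These edges meet at least three parts. They have at least four endpoints, because $F$ has no triangle. So $X$ contains at least $3m+1$ code elements and all three markers, and $\lambda(X)\ge12m+22>g$. By (\ref{eq:rare}),
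\[
G\ge\big(\tf(\Gamma)-(d(N)+14)\xi\big)\delta^\kappa\ge(\tf(\Gamma)-0.1)\,\delta^\kappa .
\]
Finally, $\Phi^+=\alpha$ and $\Pr[z(S)=0]=P_-$. So (\ref{eq:sigma}) and (\ref{eq:Delta}) give $\Delta=q(P_0G-\gamma\theta)$.
\end{proof}

\subsection{No solution gains much more}\label{sec:upper}

We first show that within one layer it is best to sell every item.

\begin{lemma}\label{lem:layer}
Every layer $(T,w)$ has $\Phi\le w(\emptyset)$. Equality holds only if $T(S)=N$ and $w(S)=w(\emptyset)$ for all $S$.
\end{lemma}

\begin{proof}
Let $I=N\setminus T(\emptyset)$. By (\ref{eq:IC}), $w(S)\le w(\emptyset)+d(S\cap I)$. Hence
\[
\Phi-w(\emptyset)\le\sum_{i\in I}(p_id_i-P_0a_i).
\]
A term with $i\notin C$ is at most $-a_i/2\le-\delta^{g+1}/2$. The terms with $i\in C$ add up to at most $14\rho<\delta^{g+1}/2$. So $\Phi<w(\emptyset)$ unless $I\subseteq C$.

Suppose $I\subseteq C$. Then $w(X)\le w(\emptyset)$ for all $X\subseteq N\setminus C$. Condition on $S\setminus C=X$, and put $I_X=C\setminus T(X)$. We have $w(S)\le w(X)+d(S\cap I_X)$, and $S=X$ with conditional probability $(1+\rho)^{-3}$. So the conditional expectation of $w(S)-a(N\setminus T(S))$ is at most
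\[
w(\emptyset)+\sum_{c\in I_X}\Big(\frac{\rho\,d_c}{1+\rho}-\frac{\rho\,(d_c+\eta_c)}{(1+\rho)^3}\Big).
\]
Each summand is negative, because $\eta_c>24\rho\ge d_c((1+\rho)^2-1)$. This proves the inequality. Equality forces every $I_X$ to be empty. Then $w(S)\le w(\emptyset)$ for all $S$, and the last claim follows since all $a_i$ are positive.
\end{proof}

For the next two lemmas, $(T,w)$ is a low layer that satisfies
\begin{equation}\label{eq:hyp}
w(Z)\ge\alpha\quad\text{for every winning }Z\text{ with }|Z|\le\ell .
\end{equation}

\begin{lemma}\label{lem:dummy}
Suppose $S$ is not rare and $i\in T(S)\setminus S$. Then either $i=k$ and $C\subseteq S$, or $i\in C$, $k\in S$ and $i\le\lev(S\cap A)$.
\end{lemma}

\begin{proof}
There is no losing $Z\supseteq S$ such that $Z+i$ wins and $|Z+i|\le\ell$. Indeed, (\ref{eq:IC}) and (\ref{eq:IR}) would give
\[
w(Z+i)\le w(S)+d(Z\setminus S)\le d(Z)<\alpha,
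\]
contrary to (\ref{eq:hyp}). We exhibit such a $Z$ in every case that the lemma excludes.

Let $X=S\cap A$. As $S$ is not rare, $S\cap B=\emptyset$ and $|X|\le h$. Choose $X'$ with $X\subseteq X'\subseteq A$ and $2m+2\le|X'|\le h$, so that $\lev(X')=3$. Put
\[
Z_0=X\cup Y(X)\cup C\cup\{k\},\qquad Z_1=X'\cup Y(X').
\]
Then $b(Z_0)=b(Z_1)=t$, and $Z_0$ wins. By (\ref{eq:win}), for $L\subseteq C+k$ the set $Z_1\cup L$ wins if and only if $d(L)\ge13$.
\begin{itemize}
\item If $i\in Y(X)$, take $Z=Z_0-i$. For any other $i\in A\cup B$, take $Z=Z_0-y_0$. In both cases $b(Z)<t\le b(Z+i)$ and $Z\supseteq C+k$.
\item If $i=k$ and $C\not\subseteq S$, take $Z=Z_1\cup(S\cap C)$.
\item If $i\in C$ and $k\notin S$, take $Z=Z_1\cup(C-i)$.
\item If $i\in C$ and $i>\lev(X)$, take $Z=Z_0-i$. It loses by (\ref{eq:win}), since $2^i>2^{\lev(X)+1}-2$.
\end{itemize}
In each case $Z\supseteq S$ and $|Z+i|\le h+s+4=\ell$.
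\end{proof}

\begin{lemma}\label{lem:sound}
$G\le(\tf(\Gamma)+0.1)\,\delta^\kappa$.
\end{lemma}

\begin{proof}
Consider first the positive part $\sum_S\omega(S)\,a(T(S)\setminus S)$ of $G$. By (\ref{eq:rare}), rare types contribute at most $n\xi\delta^\kappa$. Now let $S$ be a type with $T(S)\ne S$ that is neither rare nor of the form $X+k$ with $X\subseteq A$. By Lemma~\ref{lem:dummy}, it contains $C$, or it contains $k$ and a color item. So $\lambda(S)\ge3g+6$. Also $a(T(S)\setminus S)\le a(C+k)\le2\delta^{g+1}$. These types therefore contribute at most $2\xi\delta^\kappa$.

For $X\subseteq A$, now let $C_X=T(X+k)\setminus(X+k)$ if $X+k$ is not rare, and $C_X=\emptyset$ otherwise. By Lemma~\ref{lem:dummy}, $C_X\subseteq\{1,\dots,\lev(X)\}$. Utilities are nonnegative, so we may keep only those of the types $X+k+c$ and $X\cup C$. By (\ref{eq:weights}),
\begin{equation}\label{eq:G}
G\le(n+2)\xi\delta^\kappa+\rho^3\sum_{X\subseteq A}\omega(X)\Big(\sum_{c\in C_X}\eta_c-\pen(X)\Big),
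\end{equation}
where
\[
\pen(X)=\sum_{c\in C}u(X+k+c)-d(C_X)+u(X\cup C).
\]
Applying (\ref{eq:IC}) with $S=X+k$, and then $w(X+k)\le d(X)+13$, gives two facts.
\begin{enumerate}
\item[(i)] If $c\in C_X$ and $X\subseteq U\subseteq A$, then $u(U+k+c)\ge d_c$.
\item[(ii)] If $C_X=C$, then $u(X\cup C)\ge1$.
\end{enumerate}
By (i), $\pen(X)\ge0$ for all $X$.

Let $F=\{e:c(e)\in C_{X_e}\}$. Each $e\in F$ contributes $\delta^g$ to the sum $\sum_X\sum_{c\in C_X}\omega(X)\eta_c$. In every other term, either $|X|\ge2m+2$, or $X=X_e$ and $c<c(e)$. In both cases $\lambda(X)>8m+4+c$. By (\ref{eq:rare}), these terms add up to at most $\xi\delta^g$ for each $c$. As $(n+5)\xi\le0.1$, inequality (\ref{eq:G}) yields
\[
G\le(|F|+0.1)\,\delta^\kappa-\rho^3\sum_X\omega(X)\,\pen(X).
\]

If $F$ is triangle-free, we are done. Otherwise let $U$ be the union of the addresses of a triangle in $F$. It consists of $3m$ code elements and the three markers, so $\lambda(U)=12m+18=g-1$. By (i), $u(U+k+c)\ge d_c$ for all three $c$. Hence $\pen(U)\ge2$ if $C_U\ne C$. If $C_U=C$, then $\pen(U)\ge1$ by (ii). In both cases the subtracted sum is at least $\delta^{\kappa-1}>|F|\,\delta^\kappa$, and so $G\le0.1\,\delta^\kappa$.
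\end{proof}

\subsection{Finishing the reduction from TRI}\label{sec:finish}

\begin{lemma}\label{lem:final}
Consider a regular feasible solution.
\begin{enumerate}
\item[(a)] If $z(\emptyset)=1$, then $\Delta\le0$, with equality only for Solution 1.
\item[(b)] If $z(\emptyset)=0$, then either $\Delta\le-q$ or all of the following hold: $z(S)=0$ for every losing $S$, the low layer satisfies \emph{(\ref{eq:hyp})}, and $\Delta\le q(P_0G-\gamma\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=w(\{*\})$. It is an integer, and $\beta\le\alpha$ by (\ref{eq:IR}). Lemma~\ref{lem:layer} gives $\Phi^+\le\beta$ and $\Phi^-\le w(\emptyset)\le0$. Applying (\ref{eq:IC}) with $S'=\{*\}$ shows that, for $S\subseteq N$,
\begin{equation}\label{eq:cross}
z(S)=1\quad\Longrightarrow\quad\beta\le w(S)\le d(S).
\end{equation}
If $z(\emptyset)=1$, then $\beta\le0$, so all three terms of (\ref{eq:Delta}) are nonpositive. By Lemma~\ref{lem:layer} they all vanish only for Solution 1. This proves (a).

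Let $z(\emptyset)=0$. If $\beta\le\alpha-1$, then by (\ref{eq:qsigma})
\[
\Delta\le(1-q)(\alpha-1)-q\sigma P_0\le-(1-q)\big(1-\alpha(1-P_0)\big)+qn\le-1/2\le-q .
\]
So assume $\beta=\alpha$. By (\ref{eq:cross}), $z$ vanishes on the losing sets. Then (\ref{eq:sigma}) and (\ref{eq:Delta}) give
\[
\Delta\le q(\Phi^--\Psi-\gamma\theta)-q\sigma\Pr[S\text{ wins and }z(S)=0].
\]
The first term equals $q(P_0G-\gamma\theta)$ and is at most $qn$. A set of size at most $\ell$ has probability at least $P_0\delta^{h\ell}=P_0q/\delta$. If some winning set of that size has $z=0$, then $\Delta\le qn-P_0q/\delta\le-q$, as $q\sigma\ge1$. Otherwise (\ref{eq:cross}) gives (\ref{eq:hyp}).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:strong}]
Recall that $K-0.6\le\theta\le K-0.4$. Lemmas~\ref{lem:regular}, \ref{lem:complete}, \ref{lem:sound} and \ref{lem:final} give the following.
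\begin{itemize}
\item If $\tf(\Gamma)\ge K$, then $\drev(\calF)\ge R+0.3\,q\gamma$. Every solution that gives the special item to the all-low type earns at most $R$.
\item If $\tf(\Gamma)\le K-1$, then $\drev(\calF)=R$, and Solution 1 is the unique optimum. Every solution that withholds the special item from the all-low type earns at most $R-0.3\,q\gamma$.
\end{itemize}
For succinct TRI, this and Lemma~\ref{lem:tri} prove NEXP-hardness. Membership in NEXP was shown in Section~\ref{sec:prelim}, so Theorem~\ref{thm:main} follows.

For explicit TRI we get strong NP-hardness. Moreover, $\drev(\calF)\le\sigma+\alpha+a(N)+d(N)\le\sigma+3d(N)$, and
\[
\eps=\frac{q\gamma}{10\,(\sigma+3d(N))}
\]
is at least inverse polynomial. An estimate of $\drev(\calF)$ within a factor $1\pm\eps$ separates the two cases. So does the bundle of the all-low type in any solution with revenue at least $(1-\eps)\drev(\calF)$. This proves Theorem~\ref{thm:strong}.
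\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Both $\srev$ and $\brev$ are computable in exponential time, so the two problems are in coNEXP. If $\tf(\Gamma)<K$, then $\srev(\calF)=\brev(\calF)=\drev(\calF)=R$.

Let $\tf(\Gamma)\ge K$, and suppose an item pricing or a grand-bundle pricing is optimal. The solution it induces is regular and has $\Delta>0$, so the second alternative of Lemma~\ref{lem:final}(b) holds. By Lemma~\ref{lem:dummy} and $z(\emptyset)=0$, the all-low type buys nothing. Under an item pricing, every price must then exceed the low value of its item, so no type buys a low-valued item. Under a grand-bundle pricing, losing low-layer types buy nothing, because they have $z=0$. In either case only rare types contribute positively to $G$. Thus $G\le n\xi\delta^\kappa<\theta\delta^\kappa$ and $\Delta<0$, a contradiction. Hence both problems are coNEXP-hard.

The nondeterministic time hierarchy theorem gives $\mathrm{NEXP}\not\subseteq\mathrm{NP}$. Also $\mathrm{NEXP}\not\subseteq\mathrm{coNP}$, since otherwise $\mathrm{NEXP}=\mathrm{EXP}$ would be closed under complement and so contained in NP. This proves the first part. For the second, either $\drev(\calF)$ or the bundle of the all-low type in any optimal solution decides succinct TRI, and $\mathrm{P}\ne\mathrm{NEXP}$.
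\end{proof}

\section{Conclusions}

Optimal bundle-pricing for an additive buyer with independent values is NEXP-complete, has an efficient polynomial-time approximation scheme, and has no FPTAS unless P${}={}$NP. The lower bounds need only two values per item, and the scheme works for all discrete distributions. For any fixed accuracy, item prices together with a bounded number of bundles are enough.

Several questions remain. Optimal lottery-pricing is \#P-hard and solvable in exponential time. Is it EXP-complete, and does it have an FPTAS? Our reduction relies on the special item being allocated entirely or not at all, so it does not apply to lotteries. Does NEXP-hardness of bundle-pricing persist for i.i.d.\ values with large support, where \#P-hardness is known \cite{LLW}? Finally, our function $f(\eps)$ is of tower type, because of the search for the interval $(\tau,t]$. Can it be made singly exponential in a polynomial of $1/\eps$?

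\begin{thebibliography}{99}

\bibitem{BGN} M.~Babaioff, Y.~A. Gonczarowski and N.~Nisan. The menu-size complexity of revenue approximation. STOC 2017. Numbering refers to the full version, arXiv:1604.06580.

\bibitem{BILW} M.~Babaioff, N.~Immorlica, B.~Lucier and S.~M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.

\bibitem{CDW} Y.~Cai, N.~R. Devanur and S.~M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.

\bibitem{CH} Y.~Cai and Z.~Huang. Simple and nearly optimal multi-item auctions. SODA 2013.

\bibitem{CHK} S.~Chawla, J.~D. Hartline and R.~Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.

\bibitem{CDPSY} X.~Chen, I.~Diakonikolas, D.~Paparas, X.~Sun and M.~Yannakakis. The complexity of optimal multidimensional pricing. SODA 2014.

\bibitem{CMPY} X.~Chen, G.~Matikas, D.~Paparas and M.~Yannakakis. On the complexity of simple and optimal deterministic mechanisms for an additive buyer. SODA 2018. arXiv:1702.07032.

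\bibitem{DDT} C.~Daskalakis, A.~Deckelbaum and C.~Tzamos. The complexity of optimal mechanism design. SODA 2014.

\bibitem{GJ} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem{KMSSW} P.~K. Kothari, D.~Mohan, A.~Schvartzman, S.~Singla and S.~M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS 2019. arXiv:1905.05231.

\bibitem{LLW} B.~Liu, Z.~Liu and Z.~Wang. Optimal multi-item auctions with i.i.d.\ values. arXiv:2610.11051, 2026.

\bibitem{MS} W.~Ma and D.~Simchi-Levi. Reaping the benefits of bundling under high production costs. AISTATS 2021. arXiv:1512.02300.

\bibitem{Mye} R.~B. Myerson. Optimal auction design. \emph{Mathematics of Operations Research} 6:58--73, 1981.

\bibitem{Pap} C.~H. Papadimitriou. \emph{Computational Complexity}. Addison-Wesley, 1994.

\bibitem{PY} C.~H. Papadimitriou and M.~Yannakakis. A note on succinct representations of graphs. \emph{Information and Control} 71:181--185, 1986.

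\bibitem{Pol} S.~Poljak. A note on stable sets and colorings of graphs. \emph{Commentationes Mathematicae Universitatis Carolinae} 15:307--309, 1974.

\bibitem{Rub} A.~Rubinstein. On the computational complexity of optimal simple mechanisms. ITCS 2016.

\bibitem{RW} A.~Rubinstein and S.~M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.

\end{thebibliography}

\end{document}
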